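\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\operatorname{SL}(2,\R)}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dT}{d_{\mathcal{T}}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title[Furstenberg's theorem and simplicity of exponents]{Furstenberg's theorem and a coding-free simplicity criterion for all $\SL$-invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Teichm\"uller flow of any ergodic $\SL$-invariant probability measure on a stratum of Abelian differentials is shadowed by a random walk on the monodromy group. The walk has a finite exponential moment, its support generates the group, and its hitting measure is absolutely continuous. This extends the simplicity criterion of Eskin and Matheus from Teichm\"uller curves to all such measures, and from the Hodge bundle to all tame flat bundles with reductive monodromy. We also show that the walk can be chosen with full support only for Teichm\"uller curves. Together, these results answer a question of Eskin and Matheus. As an application, we prove that the variance is positive in the central limit theorem for exterior powers of the Kontsevich--Zorich cocycle.
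\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the works of A.~Zorich \cite{Z} and M.~Kontsevich \cite{K}, the Lyapunov exponents of the Kontsevich--Zorich cocycle have been the main tool for studying deviations of ergodic averages of translation flows. A basic question is whether they are \emph{simple}. A.~Avila and M.~Viana \cite{AV} proved this for the Masur--Veech measures, and C.~Matheus, M.~M\"oller and J.-C.~Yoccoz \cite{MMY} gave a criterion for square-tiled surfaces. Both proofs use a symbolic coding of the Teichm\"uller flow.

A.~Eskin and C.~Matheus \cite{EMa}, following a suggestion of A.~Furman, dispensed with codings in the case of Teichm\"uller curves. By a theorem of H.~Furstenberg \cite{Fu}, a Veech group carries a random walk of full support whose hitting measure is Lebesgue. This walk turns the cocycle into a product of independent matrices, to which the classical simplicity criteria apply. In a remark following their main theorem, they ask whether Furstenberg's theorem has an analog for the other $\SL$-invariant measures.

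Two later developments are closest to this question. First, simplicity results for cocycles over $\SL$-actions are now available in terms of the \emph{algebraic hull}: see Eskin--Mirzakhani \cite[Appendix C]{EMi} and Bader--Furman \cite{BF1}, and \cite{BF2} for a general framework. For the Kontsevich--Zorich cocycle, the hull was computed by Eskin--Filip--Wright \cite{EFW} using Hodge theory. These arguments do not produce a random walk on the monodromy group. Second, Eskin and Rafi \cite{ER} recently proved Furstenberg's theorem, with an exponential moment, for the Thurston measure and the whole mapping class group. Their theorem corresponds to the principal stratum of quadratic differentials; the foliations of Abelian differentials have Thurston measure zero.

The goal of this note is to answer the question for \emph{every} ergodic $\SL$-invariant probability measure on a stratum of Abelian differentials.
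\begin{itemize}
\item There is always a random walk with an exponential moment and an absolutely continuous hitting measure, whose support generates the monodromy group and whose paths follow typical geodesics at bounded distance (Theorem~\ref{t.walk}).
\item Consequently, the criterion of \cite{EMa} holds for all these measures, and for every tame flat bundle with reductive monodromy (Theorem~\ref{t.simple}).
\item The literal form of Furstenberg's theorem is false unless the measure comes from a Teichm\"uller curve. In all other cases the walk cannot have full support, and its hitting measure cannot be equivalent to Lebesgue measure (Theorem~\ref{t.rigid}).
\end{itemize}
For the Hodge bundle, the qualitative conclusion of Theorem~\ref{t.simple} can also be reached through algebraic hulls. The new points are the random walk, the obstruction to full support, and the treatment of general flat bundles from their monodromy alone. The walk also gives information that simplicity does not: Theorem~\ref{t.clt} shows that the fluctuations of the cocycle have positive variance in all exterior powers with a spectral gap, apart from one trivial exception.

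We build the walk by repeatedly subtracting translates of a density from that density. This scheme is due to C.~Connell and R.~Muchnik \cite{CM}, and it is also the basis of \cite{ER}. Here we apply it to a bump function on a single unstable plaque. The translates then have no tails, and only local estimates are needed. The generation statement is a relative of the flow group theorem of \cite{BDGGS} for strata. The obstruction is in the spirit of the theorem of V.~Gadre and J.~Maher \cite{GaMa} that random mapping classes lie in the principal stratum.

The note is organized as follows. Section~\ref{s.main} recalls the background, states the three main theorems and derives the simplicity criterion from the existence of the walk. Section~\ref{s.walk} constructs the walk, Section~\ref{s.rigid} proves the obstruction, and Section~\ref{s.clt} treats the central limit theorem.

\begin{remark}
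Theorems~\ref{t.walk} and~\ref{t.simple} apply to quadratic differentials through the orientation double cover. They do not contain the theorem of \cite{ER}, where the hitting measure charges all open sets of foliations. Theorem~\ref{t.rigid} does not conflict with that theorem, since it then concerns the mapping class group of the covering surface.
\end{remark}

\section{Lyapunov exponents of affine invariant manifolds}\label{s.main}

\subsection{Teichm\"uller flow and Kontsevich--Zorich cocycle}
Let $S$ be a closed oriented surface of genus $g\ge2$. We write $\Gamma_g$ for its mapping class group, $(\mathcal T_g,\dT)$ for its Teichm\"uller space with the Teichm\"uller distance, and $\widehat{\mathcal H}_g$ for the space of marked Abelian differentials of area one. The orbits of $g_t=\operatorname{diag}(e^t,e^{-t})\in\SL$ project to unit speed geodesics of $\mathcal T_g$.

In period coordinates on a stratum we write $\omega=(x,y)$, where $x,y\in H^1(S,\Sigma;\R)$ are the real and imaginary parts of $\omega$, and $\Sigma$ is its set of zeros. The area is the intersection number $\langle x,y\rangle$ of the absolute parts, and $g_t(x,y)=(e^tx,e^{-t}y)$.

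Let $\xi^+(\omega),\xi^-(\omega)\in\PMF$ be the projective classes of the measured foliations $|\operatorname{Re}\omega|$ and $|\operatorname{Im}\omega|$. The first foliation is constant along paths on which $x$ is constant, and the second along paths on which $y$ is constant. By Gardiner--Masur \cite{GaM}, taking the horizontal and vertical foliations is a homeomorphism from the space of nonzero quadratic differentials onto the space of filling pairs of measured foliations.

The Kontsevich--Zorich cocycle $G_t^{KZ}(\omega)$ is the identity map of $H^1(S,\R)$, from the Hodge norm at $\omega$ to the Hodge norm at $g_t\omega$. By Forni \cite{Fo}, $\|G_t^{KZ}\|=e^{|t|}$, and the exponents of any ergodic invariant probability measure satisfy $1=\lambda_1>\lambda_2$.

\subsection{Monodromy groups and random walks}
Fix an ergodic $\SL$-invariant probability measure $m$ on a stratum. By Eskin--Mirzakhani \cite{EMi}, its support is the image under a proper immersion of a connected orbifold $\M$. In period coordinates, $\M$ is locally the set
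\[
\{(x,y)\in V\times V:\langle x,y\rangle=1\}
\]
for a linear subspace $V\subset H^1(S,\Sigma;\R)$, and $m$ has a smooth positive density there. We have $\dim V=2$ exactly when $\M$ is a Teichm\"uller curve.

Let $\hM$ be a connected component of the pullback of $\M$ to $\widehat{\mathcal H}_g$, and let $\widehat m$ be the lift of $m$. The stabilizer $\Gamma\subset\Gamma_g$ of $\hM$ is the \emph{monodromy group}. It acts properly discontinuously on $\hM$, with quotient $\M$. For a Teichm\"uller curve it is the affine group. It is non-elementary, because it contains the pseudo-Anosov classes of the closed $g_t$-orbits of $\M$, and these orbits are dense by the closing lemma (see \cite{Wr}). The \emph{Lebesgue class} on $\PMF$ is the image of the class of $\widehat m$ under $\xi^+$.

Fix $X\in\mathcal T_g$. Given a probability measure $\mu$ on $\Gamma$, let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$, and put $w_n=\gamma_1\cdots\gamma_n$. We call $\mu$ \emph{non-elementary} if its support generates a non-elementary group. In this case Kaimanovich and Masur \cite{KM} proved the following.
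\begin{itemize}
\item There is a unique $\mu$-stationary probability measure $\nu$ on $\PMF$, called the \emph{hitting measure}. It has no atoms and is carried by minimal uniquely ergodic foliations.
\item Almost surely $w_nX$ converges to a point of $\PMF$, whose law is $\nu$.
\item If $\mu$ has a finite first moment for $\dT$, then $(\PMF,\nu)$ is the Poisson boundary.
\end{itemize}
Under the last assumption, the \emph{drift} $\ell(\mu)=\lim\dT(X,w_nX)/n$ exists almost surely.

A representation $\rho:\Gamma\to\operatorname{GL}(E)$ on a finite-dimensional real vector space is \emph{tame} if $E$ carries a continuous family of Euclidean norms $\|\cdot\|_\omega$, $\omega\in\hM$, such that
\[
\|\rho(\gamma)v\|_{\gamma\omega}=\|v\|_\omega,\qquad
\|v\|_{g_t\omega}\le e^{C|t|}\|v\|_\omega .
\]
Let $s_1(t,\omega)\ge s_2(t,\omega)\ge\cdots$ be the logarithms of the singular values of the identity map $(E,\|\cdot\|_\omega)\to(E,\|\cdot\|_{g_t\omega})$. The \emph{Lyapunov exponents} of $\rho$ are the $m$-almost sure limits $\lambda_i(E)=\lim s_i(t,\omega)/t$.

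Every $\Gamma$-invariant subspace of $H^1(S,\R)$ is tame for the Hodge norm. The Zariski closure of $\Gamma$ acting on such a subspace has a semisimple identity component. This follows from Deligne's theorem \cite{De}, since $\M$ is quasi-projective \cite{Fi1}.

\subsection{Furstenberg's theorem and the simplicity criterion}

\begin{theorem}\label{t.walk}
For every ergodic $\SL$-invariant probability measure $m$, there is a probability measure $\mu$ on $\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] The support of $\mu$ generates $\Gamma$ as a group, and $\sum_\gamma\mu(\gamma)e^{\alpha \dT(X,\gamma X)}<\infty$ for some $\alpha>0$.
\item[(ii)] The hitting measure $\nu$ is absolutely continuous with respect to the Lebesgue class, and $(\PMF,\nu)$ is the Poisson boundary.
\item[(iii)] There is a compact set $K\subset\hM$ with the following property. The walk can be coupled with a random point $\omega\in\hM$, whose law is absolutely continuous with respect to $\widehat m$, and with times $T_0=0$, $T_{n+1}\ge T_n+1$, so that
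\[
g_{T_n}\omega\in w_nK\quad\text{for all }n\ge0 .
\]
\item[(iv)] We have $\ell(\mu)>0$. For every tame $\rho$, the Lyapunov exponents of the random product $\rho(\gamma_n)^{-1}\cdots\rho(\gamma_1)^{-1}$ are the numbers $\ell(\mu)\lambda_i(E)$.
\end{itemize}
\end{theorem}

We use the terminology of \cite{EMa} for a group of matrices. It is \emph{strongly irreducible} if it preserves no finite union of proper nonzero subspaces. It has the \emph{contraction property} if every probability measure on projective space that vanishes on proper subspaces has translates converging to a Dirac mass. A symplectic group in dimension $2d$ is \emph{pinching and twisting} if it contains two elements $A$ and $B$ as follows. The eigenvalues of $A$ are real with distinct moduli, and $BF\cap F'=0$ whenever $F$ is isotropic, $F'$ is co-isotropic, both are $A$-invariant, and $\dim F+\dim F'=2d$.

\begin{theorem}\label{t.simple}
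Let $m$ be any ergodic $\SL$-invariant probability measure. Let $\rho$ be a tame representation such that the Zariski closure $H$ of $\rho(\Gamma)$ is reductive, for instance a flat subbundle of the Hodge bundle. Let $\fa$ be a Cartan subspace of $H$ and $\fa^{++}$ an open Weyl chamber. Then there is $\lambda\in\fa^{++}$ such that the Lyapunov exponents of $\rho$ are the numbers $\chi(\lambda)$, where $\chi$ runs over the weights of $\fa$ on $E$, with multiplicity. In particular:
\begin{itemize}
\item[(a)] if $\rho(\Gamma)$ is strongly irreducible and has the contraction property, then $\lambda_1(E)>\lambda_2(E)$;
\item[(b)] if $H=\Sp(E)$, then the spectrum is simple;
\item[(c)] if $\rho(\Gamma)\subset\Sp(E)$ is pinching and twisting, then the spectrum is simple.
\end{itemize}
\end{theorem}

For Teichm\"uller curves without automorphisms and blocks of the Hodge bundle, items (a)--(c) are the main theorem of \cite{EMa}. The next result shows that ``as a group'' and ``absolutely continuous'' in Theorem~\ref{t.walk} cannot be strengthened to ``as a semigroup'' and ``equivalent''.

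\begin{theorem}\label{t.rigid}
Suppose that $\M$ is not a Teichm\"uller curve. Let $\mu$ be a non-elementary probability measure on $\Gamma$ whose hitting measure $\nu$ has $\Gamma$-invariant support.
\begin{itemize}
\item[(a)] We have $\nu(\xi^+(\widehat{\mathcal H}_g))=0$. In particular, $\nu$ is singular with respect to the Lebesgue class.
\item[(b)] If $\mu$ has a finite first moment, then the top exponent of the walk on $H^1(S,\R)$ is strictly smaller than $\ell(\mu)$. Thus Theorem~\ref{t.walk}(iv) fails for $\mu$.
\end{itemize}
\end{theorem}

The support of $\nu$ is invariant if $\supp\mu$ generates $\Gamma$ as a semigroup, and also if $\nu$ belongs to the Lebesgue class. Combining this with Furstenberg's theorem \cite{Fu} for the Veech group, we obtain:

\begin{corollary}
The following are equivalent: $\M$ is a Teichm\"uller curve; some measure of full support on $\Gamma$ has a hitting measure that is not singular with respect to the Lebesgue class; some non-elementary measure on $\Gamma$ has its hitting measure in the Lebesgue class.
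\end{corollary}

We now derive Theorem~\ref{t.walk}(iv) and Theorem~\ref{t.simple} from items (i) and (iii) of Theorem~\ref{t.walk}.

\begin{proof}[Proof of Theorem~\ref{t.walk}(iv)]
Since $g_t\omega$ projects to a geodesic, (iii) gives $T_n=\dT(X,w_nX)+O(1)$. Hence $T_n/n\to\ell(\mu)\ge1$. The norms $\|\cdot\|_z$, $z\in K$, are uniformly equivalent, so
\begin{equation}\label{e.compare}
s_i(T_n,\omega)=\log\big(i\text{-th singular value of }\rho(w_n)^{-1}\big)+O(1).
\end{equation}
Taking $n=1$ shows that $\log\|\rho(\gamma)^{\pm1}\|\le C(1+\dT(X,\gamma X))$ on $\supp\mu$. So the random product has an exponential moment. The law of $\omega$ is absolutely continuous, so $s_i(T_n,\omega)/T_n\to\lambda_i(E)$ almost surely. Dividing \eqref{e.compare} by $n$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.simple}]
The Zariski closure of a semigroup of invertible matrices is a group. So by (i), the semigroup generated by $\rho(\supp\mu)$ is Zariski dense in $H$. Let $H^\circ$ be the Zariski identity component of $H$, and observe the walk only at the times when $\rho(w_n)\in H^\circ$. This gives a new random walk, which still satisfies (iii). It has an exponential moment, because return times of a walk on a finite group have exponential tails. Its semigroup is Zariski dense in $H^\circ$. We work with this walk from now on and call its drift $\ell$.

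Let $\kappa:H^\circ\to\overline{\fa^{++}}$ be the Cartan projection. For a suitable Euclidean norm on $E$, the logarithms of the singular values of $h\in H^\circ$ are the numbers $\chi(\kappa(h))$. Consider a Zariski dense random walk with a finite first moment on a connected real reductive group. By Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}, its Cartan projection divided by $n$ converges almost surely to a vector of $\fa^{++}$; see \cite[Chapter 10]{BQ}. Write this limit as
\begin{equation}\label{e.lln}
\kappa(\rho(w_n)^{-1})/n\longrightarrow\ell\lambda .
\end{equation}
The main assertion now follows from \eqref{e.compare}, and (b) is a special case of it.

In case (a), $H^\circ$ acts irreducibly. The contraction property makes the ratio of the first two singular values unbounded on $H$, so the highest weight space is a line. Every other weight is smaller by a nonempty sum of positive roots, which proves (a).

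In case (c), replace $A$ by a power and choose $\fa$ so that $\log A\in\overline{\fa^{++}}$. Let $e_1,\dots,e_d,e_{-d},\dots,e_{-1}$ be eigenvectors of $A$, by decreasing eigenvalue. They are weight vectors, with weights $\chi_{\pm i}=\pm\chi_i$. Fix $k\le d$. The vector $f=e_1\wedge\dots\wedge e_k$ spans the top eigenspace of $A$ on $\Lambda^kE$. So it is a highest weight vector, and its weight $\varpi=\chi_1+\dots+\chi_k$ has multiplicity one. Thus $f$ generates an irreducible $H^\circ$-module $W$, which is an isotypic component. Let $W'$ be the sum of the other isotypic components. The coefficient of $f$ vanishes on $W'$.

Twisting says that $Be_I$ has a nonzero coefficient of $f$ for every isotropic monomial $e_I$ of degree $k$. Now $B$ permutes the isotypic components, and $Bf\notin W'$. Hence $BW=W$ and $BW'=W'$. It follows that $e_I\notin W'$, so the weight of $e_I$ is a weight of $W$. If $e_I\ne f$, this weight is therefore smaller than $\varpi$ at $\lambda$. Take $I=\{1,\dots,k-1,k+1\}$ for $k<d$, and $I=\{1,\dots,d-1,-d\}$ for $k=d$. We get $\chi_1(\lambda)>\dots>\chi_d(\lambda)>0$.
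\end{proof}

\section{Construction of the random walk}\label{s.walk}

This section proves items (i)--(iii) of Theorem~\ref{t.walk}. After fixing a chart, we proceed in two main steps. We show that all orbits of an unstable plaque, except for an exponentially small set, return often to the chart (Proposition~\ref{p.ld}). We then use these returns to write a bump function on the plaque as an average of its own translates (Proposition~\ref{p.decomp}).

\subsection{A product chart}
In this section $\|\cdot\|$ denotes the Avila--Gou\"ezel--Yoccoz norm
\[
\|v\|_\omega=\sup_\sigma|v(\sigma)|/|\omega(\sigma)|,
\]
where $\sigma$ runs over the saddle connections of $\omega$. It is a continuous $\Gamma$-invariant Finsler norm on $\hM$ \cite{AGY}, and we use it to measure lengths and distances.

A path is \emph{unstable} if $y$ is constant along it, and \emph{stable} if $x$ is constant along it. For an unstable vector $(v,0)$ we have
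\[
\|Dg_t(v,0)\|_{g_t\omega}=\sup_\sigma\frac{|v(\sigma)|}{|x(\sigma)+ie^{-2t}y(\sigma)|}.
\]
So the length of an unstable path is a nondecreasing function of $t$. Similarly, the length of a stable path is nonincreasing. The flow direction has norm one.

The exponents of $g_t$ on unstable vectors are at least $1-\lambda_2>0$, and symmetrically for stable vectors \cite{Fo}. By continuity and monotonicity, we can therefore fix a point $\omega_0=(x_0,y_0)$, a relatively compact neighborhood $\U$ of it, and $T\ge1$ such that
\begin{equation}\label{e.half}
\|Dg_{-t}v^u\|\le\tfrac12\|v^u\|,\qquad\|Dg_tv^s\|\le\tfrac12\|v^s\|\qquad(t\ge T)
\end{equation}
for all unstable vectors $v^u$ and stable vectors $v^s$ based in $\U$.

Put $V^+=\{v\in V:\langle v,y_0\rangle=0\}$ and $V^-=\{v\in V:\langle x_0,v\rangle=0\}$, with Euclidean norms $|\cdot|$. The formula
\[
\omega(a,u,s)=g_s\Big(x_0+a,\ \frac{y_0+u}{\langle x_0+a,y_0+u\rangle}\Big),\qquad(a,u,s)\in V^+\times V^-\times\R,
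\]
defines coordinates near $\omega_0$. We shrink $\U$ so that it lies well inside this chart, its projection to $\mathcal T_g$ has diameter at most $1$, and $\omega\mapsto\omega^2$ is injective on it.

Write $\omega_a=\omega(a,0,0)=(x_0+a,y_0)$. The class $\xi^+(\omega(a,u,s))$ depends only on $a$; call it $\xi(a)$. \emph{The map $\xi$ is injective on $\{a:\omega_a\in\U\}$.} Indeed, the $\omega_a$ have the same horizontal foliation and the same area, so $\xi(a)$ determines $\omega_a^2$.

For $z=(x,y)$ near $\omega_0$, the unstable plaque through $z$ is parametrized by
\[
p_z(b)=\Big(\frac{x_0+b}{\langle x_0+b,y\rangle},\ y\Big),\qquad b\in V^+ .
\]
The first chart coordinate of $p_z(b)$ is $b$.

Let $D\subset V^+$ be the closed ball of radius $r$ about $0$, and $D'$ the closed ball of radius $r/2$. The constants in $O(r)$ and $\asymp$ will depend only on the chart. We take $r$ so small that all points at distance $O(r)$ from $\omega_0$ which occur below lie in $\U$. Let $U$ be the open ball about $\omega_0$ of radius $\varepsilon\le r$, where $\varepsilon$ is so small that the first coordinate maps $U$ into $D'$. The positive constants $C,c$ may depend on all these choices and may change from line to line.

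For $v\in V^+$, put $|v|_{a,t}=\|Dg_t(v,0)\|_{g_t\omega_a}$. This is nondecreasing in $t$, and $|v|_{a,0}\asymp|v|$.

\begin{lemma}\label{l.contract}
There is $n_0$ such that an orbit segment of length at most $T$ meets $\gamma\U$ for at most $n_0$ elements $\gamma\in\Gamma$. Moreover, there is $\zeta<1$ such that, if $\{g_s\omega_a:t\le s\le t'\}$ meets $\gamma\U$ for $n$ distinct elements $\gamma$, then
\[
|v|_{a,t}\le C\zeta^n|v|_{a,t'}.
\]
\end{lemma}

\begin{proof}
The first claim follows from proper discontinuity. For the second, cut $[t,t']$ into intervals of length $T$. At least $n/n_0$ of them contain a visit to $\Gamma\U$. So we can select at least $n/(2n_0)-1$ visits in $[t+T,t']$ that are pairwise at least $T$ apart. By \eqref{e.half}, each of them contributes a factor $1/2$.
\end{proof}

\subsection{Frequency of returns}
Let $N(a,t)$ be the number of $\gamma\in\Gamma$ such that $g_s\omega_a\in\gamma U$ for some $s\in[0,t]$.

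\begin{proposition}\label{p.ld}
There is $\eta>0$ such that $\operatorname{Leb}\{a\in D:N(a,t)\le\eta t\}\le Ce^{-\eta t}$ for all $t\ge0$.
\end{proposition}

\begin{proof}
We first show that every nonempty open set $O\subset\M$ satisfies
\begin{equation}\label{e.ld}
m\big\{\omega:\operatorname{Leb}\{s\in[0,t]:g_s\omega\in O\}\le ct\big\}\le Ce^{-ct}
\end{equation}
for some $c>0$.

Choose a nonempty open set $O'$, a neighborhood $\Omega'$ of the identity in $\SL$, and $\tau\in(0,1/2)$, such that $g_s\Omega'O'\subset O$ for $0\le s\le\tau$. The shadowing lemma for the geodesic flow of the hyperbolic plane gives a bounded open neighborhood $\Omega$ of the identity with the following property. For any $b_1,b_2,\ldots\in\Omega g_1$, there are $h\in\SL$ and times $t_0=0$, $\frac12\le t_{n+1}-t_n\le2$, such that
\[
g_{t_n}h\in\Omega'b_n\cdots b_1\quad\text{for all }n .
\]

Let the $b_n$ be independent and uniformly distributed in $\Omega g_1$, and put $Pf(\omega)=\mathbb E f(b_1\omega)$. By Avila--Gou\"ezel \cite{AG}, the representation of $\SL$ on $L^2_0(m)$ has no almost invariant vectors. The law of $b_1$ is uniform on an open set, so $P$ has norm less than $1$ on $L^2_0(m)$ \cite[Appendix G]{BHV}.

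Let $Q$ be multiplication by $\exp(-1_{O'})$. Then $\|PQ\|<1$ on $L^2(m)$. Otherwise there would be unit vectors $f_j$ with $\|PQf_j\|\to1$. This forces $f_j1_{O'}\to0$, and forces $Qf_j$ to approach the constants, which is absurd.

Write $\|PQ\|=e^{-2\eta_1}$ and $S_n(\omega)=\#\{1\le j\le n:b_j\cdots b_1\omega\in O'\}$. Then
\[
\mathbb E\int e^{-S_n}\,dm=\langle(PQ)^n1,1\rangle\le e^{-2\eta_1n},
\]
so $\mathbb E\,m\{S_n\le\eta_1n\}\le e^{-\eta_1n}$. Fix a sequence $(b_j)$ for which $m\{S_n\le\eta_1n\}\le e^{-\eta_1n}$, and let $h$ be given by shadowing. The orbit of $h\omega$ spends time at least $\tau S_n(\omega)$ in $O$ during $[0,2n+1]$. Since $h$ preserves $m$, we obtain \eqref{e.ld}.

Now let $U_0$ be the ball of radius $\varepsilon/2$ about $\omega_0$, and let $O$ be its image in $\M$. Stable paths are not expanded, so there is $\varepsilon'>0$ such that
\begin{equation}\label{e.thick}
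\operatorname{dist}\big(g_t\omega(a,u,s),g_t\omega_a\big)<\varepsilon/2\qquad(a\in D,\ |u|,|s|\le\varepsilon',\ t\ge0).
\end{equation}
An orbit spends time at most $1$ in each $\gamma\U$. Hence $N(a,t)$ is at least the time spent in $O$ during $[0,t]$ by the projection of the orbit of $\omega(a,u,s)$. On this box, $\widehat m$ is comparable to $da\,du\,ds$, and the projection to $\M$ has bounded multiplicity. The proposition follows from \eqref{e.ld}.
\end{proof}

\subsection{Admissible returns}
Call $\gamma\in\Gamma$ a \emph{return} if $g_t\omega_a\in\gamma U$ for some $a\in D$ and $t\ge0$. For each return we fix one such pair $(a_\gamma,t_\gamma)$ and put $z_\gamma=\gamma^{-1}g_{t_\gamma}\omega_{a_\gamma}\in U$. By proper discontinuity, only finitely many returns have $t_\gamma$ below a given bound.

Every point of $g_{-t_\gamma}\gamma\,p_{z_\gamma}(D)$ is joined to $\omega_{a_\gamma}$ by an unstable path of length $O(r)$. Such a path stays in the chart. So there is an embedding $\varphi_\gamma:D\to V^+$ defined by
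\begin{equation}\label{e.phi}
g_{t_\gamma}\omega_{\varphi_\gamma(b)}=\gamma\,p_{z_\gamma}(b)\in\gamma\U .
\end{equation}
Put $P_\gamma=\varphi_\gamma(D)$. From \eqref{e.phi} we read off
\begin{equation}\label{e.equiv}
\xi\circ\varphi_\gamma=\gamma\circ\xi,\qquad|D\varphi_\gamma(b)v|_{\varphi_\gamma(b),t_\gamma}\asymp|v| .
\end{equation}
The maps $g_t$ and $\gamma$ are linear in period coordinates. Hence $\varphi_\gamma$ is the composition of $p_{z_\gamma}$ with an affine isomorphism. The maps $p_z$, $z\in\overline U$, form a compact smooth family. Therefore \emph{$\log|\det D\varphi_\gamma|$ has derivative bounded on $D$, uniformly in $\gamma$.}

Let $\delta(a)=r-|a|$. We call a return $\gamma$ \emph{admissible} if $t_\gamma\ge T+1$ and
\begin{equation}\label{e.adm}
|v|\le\delta(a)\,|v|_{a,t_\gamma}\qquad\text{for all }a\in P_\gamma,\ v\in V^+ .
\end{equation}
In this case $P_\gamma$ lies in the interior of $D$. Moreover $\|D\varphi_\gamma\|=O(r)$ by \eqref{e.equiv}, so we may assume $\|D\varphi_\gamma\|\le1/2$.

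\begin{lemma}\label{l.adm}
Suppose that $|a|<r$, $t\ge0$ and $g_t\omega_a\in\gamma U$. Then $a\in\varphi_\gamma(D')$ and $|t-t_\gamma|\le1$. Moreover, $\gamma$ is admissible if
\[
N(a,t)\ge n(a):=C_1\big(1+\log(r/\delta(a))\big),
\]
where $C_1$ is a sufficiently large constant.
\end{lemma}

\begin{proof}
Let $b\in D'$ be the first coordinate of $\gamma^{-1}g_t\omega_a$. Then $\xi(a)=\gamma\xi(b)=\xi(\varphi_\gamma(b))$. So $a=\varphi_\gamma(b)$, by the injectivity of $\xi$. Both $g_t\omega_a$ and $g_{t_\gamma}\omega_a$ lie in $\gamma\U$, hence $|t-t_\gamma|\le1$.

Let $a'\in P_\gamma$. For $s\le t_\gamma$, the points $g_s\omega_a$ and $g_s\omega_{a'}$ are joined by an unstable path of length $O(r)$. So the orbit of $\omega_{a'}$ meets $\gamma'\U$ during $[0,t_\gamma]$ for at least $N-n_0$ elements $\gamma'$, where $N=N(a,t)$. By Lemma~\ref{l.contract},
\[
|v|\le C\zeta^N|v|_{a',t_\gamma}\qquad(a'\in P_\gamma).
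\]
With \eqref{e.equiv}, this gives $\operatorname{diam}P_\gamma\le C\zeta^N$. If $N\ge n(a)$ and $C_1$ is large, both constants $C\zeta^N$ are at most $\delta(a)/2$. Then $\delta\ge\delta(a)/2$ on $P_\gamma$, and \eqref{e.adm} holds. Finally, $t_\gamma\ge T+1$ for large $C_1$, by the first part of Lemma~\ref{l.contract}.
\end{proof}

\subsection{The stationarity equation}
Let $\psi$ be the probability density on $V^+$ proportional to $(r^2-|a|^2)_+^2$. It is of class $C^1$, and in the interior of $D$ it satisfies
\begin{equation}\label{e.psi}
\psi(a)\le C\delta(a)^2,\qquad|d\psi(a)v|\le2\psi(a)|v|/\delta(a).
\end{equation}
Let $\psi_\gamma$ be the density of $(\varphi_\gamma)_*(\psi\,da)$.

\begin{proposition}\label{p.decomp}
There is a probability measure $\mu$, whose support is the set of admissible returns, such that
\[
\psi=\sum_\gamma\mu(\gamma)\psi_\gamma\ \text{ a.e.},\qquad\mu\{\gamma:t_\gamma>t\}\le Ce^{-ct}.
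\]
\end{proposition}

\begin{proof}
List the admissible returns by nondecreasing $t_\gamma$. We write $t_k,\varphi_k,P_k,\psi_k$ for the objects attached to the $k$-th one, and put $h_k=\psi_k/\max\psi_k$. The function $h_k$ is $C^1$ on $V^+$ and is supported in $P_k$. The bound on $\log|\det D\varphi_k|$ and \eqref{e.equiv} give
\begin{equation}\label{e.spike}
0\le h_k\le1,\qquad h_k\ge c\ \text{ on }\varphi_k(D'),\qquad|dh_k(a)v|\le C|v|_{a,t_k}.
\end{equation}

Fix $\theta>0$ with $\zeta<1-\theta$. Define
\[
f_0=\psi,\qquad m_k=\min_{P_k}f_{k-1},\qquad f_k=f_{k-1}-\theta m_kh_k .
\]
Then $(1-\theta)f_{k-1}\le f_k\le f_{k-1}$, and $f_k=f_{k-1}$ outside $P_k$. In particular $f_k>0$ in the interior of $D$, so $m_k>0$.

We claim that
\begin{equation}\label{e.grad}
|df_{k-1}(a)v|\le Cf_{k-1}(a)\,|v|_{a,t_k}\qquad(a\in P_k),
\end{equation}
with $C$ independent of $k$. Let $j_1<\dots<j_n$ be the indices $j<k$ with $a\in P_j$, and put $j_{n+1}=k$. For $1\le i\le n+1$ we have
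\[
f_{j_i-1}(a)\le(1-\theta)^{-(n+1-i)}f_{k-1}(a),\qquad|v|_{a,t_{j_i}}\le C\zeta^{\,n+1-i}|v|_{a,t_k}.
\]
The second inequality is Lemma~\ref{l.contract}: by \eqref{e.phi}, the orbit of $\omega_a$ lies at time $t_{j_l}$ in the translate of $\U$ by the $j_l$-th admissible return, for every $l$.

By \eqref{e.psi} and the admissibility of the $j_1$-th return,
\[
|d\psi(a)v|\le2\psi(a)|v|_{a,t_{j_1}}=2f_{j_1-1}(a)|v|_{a,t_{j_1}} .
\]
Now differentiate $f_{k-1}=\psi-\theta\sum_{j<k}m_jh_j$ at $a$. Only the indices $j_1,\dots,j_n$ contribute, and $m_{j_i}\le f_{j_i-1}(a)$. By \eqref{e.spike},
\[
|df_{k-1}(a)v|\le C\sum_{i=1}^{n+1}f_{j_i-1}(a)|v|_{a,t_{j_i}}\le Cf_{k-1}(a)|v|_{a,t_k}\sum_{l\ge0}\Big(\frac\zeta{1-\theta}\Big)^l .
\]
This proves \eqref{e.grad}.

By \eqref{e.grad} and \eqref{e.equiv}, the functions $\log f_{k-1}\circ\varphi_k$ are uniformly Lipschitz on $D$. So $f_{k-1}\le Cm_k$ on $P_k$. By \eqref{e.spike}, there is $c_1>0$ such that
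\begin{equation}\label{e.gain}
f_k\le e^{-c_1}f_{k-1}\quad\text{on }\varphi_k(D').
\end{equation}
Decreasing $c_1$, we may assume $c_1C_1\le2$.

Let $R_t=f_k$, where $k$ is the number of admissible returns with $t_\gamma\le t+1$. Fix $a$ in the interior of $D$. By Lemma~\ref{l.adm}, at most $n(a)+n_0$ of the elements counted by $N(a,t)$ are not admissible. Each of the others satisfies $t_\gamma\le t+1$ and $a\in\varphi_\gamma(D')$. Hence \eqref{e.gain} and \eqref{e.psi} give
\[
R_t(a)\le\psi(a)\,e^{-c_1(N(a,t)-n(a)-n_0)}\le C\delta(a)^2\Big(\frac r{\delta(a)}\Big)^{c_1C_1}e^{-c_1N(a,t)}\le Ce^{-c_1N(a,t)} .
\]
By Proposition~\ref{p.ld}, $\int R_t\le Ce^{-ct}$. In particular $\psi=\sum_k\theta m_kh_k$ almost everywhere. Give the $k$-th admissible return the mass $\theta m_k\int h_k>0$. This defines $\mu$, and $\mu\{t_\gamma>t+1\}=\int R_t$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.walk}}
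We have $\dT(X,\gamma X)\le t_\gamma+C$, so $\mu$ has an exponential moment. By \eqref{e.equiv} and Proposition~\ref{p.decomp}, the measure
\[
\nu=\xi_*(\psi\,da)
\]
is $\mu$-stationary. It is absolutely continuous with respect to the Lebesgue class. Once we know that $\supp\mu$ generates $\Gamma$, item (ii) follows from \cite{KM}. It remains to prove the generation statement and (iii).

\emph{Generation.} Let $\Gamma'$ be the group generated by the admissible returns. Let $U_1\subset U_0$ be a ball about $\omega_0$ contained in the box $|a|\le r/2$, $|u|,|s|\le\varepsilon'$. By \eqref{e.thick} and Lemma~\ref{l.adm}, there is $n_1$ with the following property: if an orbit segment goes from $\gamma U_1$ to $\gamma''U_1$ and meets at least $n_1$ translates of $U_1$, then $\gamma^{-1}\gamma''$ is admissible.

Suppose that the forward orbit of $\omega$ meets infinitely many translates of $U_1$. If the full orbit meets $\gamma U_1$ and $\gamma'U_1$, then comparing both visits with a much later one gives $\gamma\Gamma'=\gamma'\Gamma'$. Call this coset $\Phi(\omega)$. The map $\Phi$ is $\Gamma$-equivariant.

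Let $U_2$ be the ball concentric with $U_1$ of half the radius. Let $\mathcal G$ be the set of points whose forward and backward orbits both meet infinitely many translates of $U_2$. By ergodicity $\mathcal G$ has full measure, so it is dense.

Every point of $\hM$ has a neighborhood in which any two points $\omega,\omega'\in\mathcal G$ can be connected as follows. There is a point $\omega''$ joined to $\omega$ by a stable path and a flow segment, and joined to $\omega'$ by an unstable path, with total length less than the radius of $U_2$. The orbit of $\omega''$ then meets $\gamma U_1$ whenever the forward orbit of $\omega$, or the backward orbit of $\omega'$, meets $\gamma U_2$. Hence $\Phi(\omega)=\Phi(\omega'')=\Phi(\omega')$.

So $\Phi|_{\mathcal G}$ extends to a locally constant equivariant map $\hM\to\Gamma/\Gamma'$. As $\hM$ is connected, this map is constant. Therefore $\Gamma'=\Gamma$.

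\emph{Shadowing.} The maps $\varphi_\gamma$, $\gamma\in\supp\mu$, are $\frac12$-contractions of $D$. So the limits
\[
a_n=\lim_{k\to\infty}\varphi_{\gamma_{n+1}}\circ\dots\circ\varphi_{\gamma_k}(0)
\]
exist, and $a_{n-1}=\varphi_{\gamma_n}(a_n)$. By Proposition~\ref{p.decomp}, $a_0$ has law $\psi\,da$.

Write $p_{z_{\gamma_n}}(a_n)=\omega(a_n,u_n,s_n)$, where $|u_n|,|s_n|=O(r)$. Put $\tau_n=t_{\gamma_n}-s_n\ge T$ and $T_n=\tau_1+\dots+\tau_n$. By \eqref{e.phi},
\[
\gamma_n^{-1}g_{\tau_n}\omega_{a_{n-1}}=\omega(a_n,u_n,0).
\]
This point is joined to $\omega_{a_n}$ by a stable path of length at most $L$, where $L=O(r)$.

We claim that $w_n^{-1}g_{T_n}\omega_{a_0}$ is joined to $\omega_{a_n}$ by a stable path of length at most $2L$. Suppose that this holds for $n-1$. The path lies in $\U$, so by \eqref{e.half} its image under $\gamma_n^{-1}g_{\tau_n}$ has length at most $L$. Appending the path just described proves the claim for $n$.

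Finally, let $\omega=\omega(a_0,u,s)$, where $(u,s)$ is uniform in $\{|u|,|s|\le\varepsilon'\}$ and independent of the walk. The law of $\omega$ is absolutely continuous. By \eqref{e.thick} and the claim, $g_{T_n}\omega\in w_n\U$ for all $n$. This is (iii) with $K=\overline\U$. \qed

\section{Random walks of full support}\label{s.rigid}

We now prove Theorem~\ref{t.rigid}, so we assume $\dim V\ge3$. The idea is that the past and the future of a random walk are independent, whereas two foliations of $\M$ need not come from a common Abelian differential.

Let $Z=\{(\xi^-(\omega),\xi^+(\omega)):\omega\in\widehat{\mathcal H}_g\}$, and let $Z^*\subset\PMF^2$ be the union of $Z$ with the set of non-filling pairs. Filling is an open condition, and squares of Abelian differentials form a closed set of quadratic differentials. By the Gardiner--Masur theorem, $Z^*$ is closed. It is also $\Gamma_g$-invariant.

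By McCarthy--Papadopoulos \cite{MP}, $\Gamma$ has a unique minimal nonempty closed invariant set $\Lambda\subset\PMF$. It carries a stationary measure for every $\mu$ on $\Gamma$. By uniqueness, it carries the hitting measure of every non-elementary $\mu$. In particular, Section~\ref{s.walk} shows that $\xi(D)\subset\Lambda$.

\begin{lemma}\label{l.pair}
The set $\Lambda\times\Lambda$ is not contained in $Z^*$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the countable set of classes $\sigma\in H_1(S,\Sigma;\mathbb Z)$ on which $V$ does not vanish identically. It contains the classes of all saddle connections of the surfaces $\omega_a$.

For almost every $a\in D$, the foliation $\xi(a)$ is minimal and uniquely ergodic, and $x=x_0+a$ vanishes on no element of $\mathcal S$. Fix such an $a$ in the interior of $D$. Since $\dim V^+\ge2$, there is a nonzero $v\in V^+$ with $\langle x,v\rangle=0$. Choose a small $s\ne0$ such that $x'=x+sv$ vanishes on no element of $\mathcal S$, and put $a'=a+sv$.

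Neither $\omega_a$ nor $\omega_{a'}$ has a vertical saddle connection, and $\langle x,x'\rangle=0$. The pair $(\xi(a'),\xi(a))$ fills, because $\xi(a)$ is minimal and uniquely ergodic and $\xi(a')\ne\xi(a)$.

Suppose that this pair equals $(\xi^-(\omega'),\xi^+(\omega'))$ for an Abelian differential $\omega'$. The cohomology class of an oriented measured foliation is dual to the corresponding oriented measured geodesic lamination. Our two laminations are minimal, so each has only two orientations. Hence the absolute classes of $\operatorname{Re}\omega'$ and $\operatorname{Im}\omega'$ are real multiples of those of $x$ and $x'$. Then $\omega'$ has area zero, a contradiction.
\end{proof}

Let $\mu$ be as in Theorem~\ref{t.rigid}, so that $\supp\nu=\Lambda$. Let $\check\nu$ be the hitting measure of $\check\mu(\gamma)=\mu(\gamma^{-1})$. For a two-sided independent sequence $(\gamma_n)_{n\in\mathbb Z}$ with law $\mu$, put
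\[
\xi_+=\lim\gamma_1\cdots\gamma_nX,\qquad\xi_-=\lim\gamma_0^{-1}\cdots\gamma_{-n}^{-1}X .
\]
The pair $(\xi_-,\xi_+)$ has law $\check\nu\otimes\nu$, and the shift replaces it by $\gamma_1^{-1}(\xi_-,\xi_+)$. By ergodicity of the shift, $(\check\nu\otimes\nu)(Z^*)$ is $0$ or $1$.

If it were $1$, then $\supp\check\nu\times\Lambda\subset Z^*$. The closed $\Gamma$-invariant set $\{\xi':\{\xi'\}\times\Lambda\subset Z^*\}$ would then be nonempty, so it would contain $\Lambda$. This contradicts Lemma~\ref{l.pair}. Therefore
\begin{equation}\label{e.zero}
(\check\nu\otimes\nu)(Z^*)=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.rigid}(a)]
The strata of $\widehat{\mathcal H}_g$ are covered by countably many product charts. In such a chart, every vertical foliation occurs together with one fixed horizontal foliation. So it suffices to show, for each $\xi_0\in\PMF$, that $A=\{\xi':(\xi_0,\xi')\in Z\}$ has $\nu(A)=0$.

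By stationarity and the invariance of $Z$, for every $n$,
\[
\nu(A)=\sum_\gamma\mu^{*n}(\gamma)\,\nu\{\xi':(\gamma^{-1}\xi_0,\xi')\in Z\}\le\big((\check\mu^{*n}*\delta_{\xi_0})\otimes\nu\big)(Z^*).
\]
The Ces\`aro averages of $\check\mu^{*n}*\delta_{\xi_0}$ converge weakly to $\check\nu$, by uniqueness of the stationary measure. Since $Z^*$ is closed, \eqref{e.zero} gives $\nu(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rigid}(b)]
Along the Teichm\"uller geodesic of a unit area quadratic differential $q$, the logarithmic derivative of the Hodge norm is bounded in absolute value by
\[
\beta(q)=\max_{\alpha}\Big|\int\alpha^2\,\frac{\bar q}{|q|}\Big|\Big/\int|\alpha|^2,
\]
where $\alpha$ runs over the nonzero holomorphic $1$-forms. This is the Ahlfors--Rauch formula; see \cite{Fo,McM}. The function $\beta$ is continuous and $\Gamma_g$-invariant, and $\beta\le1$. Equality holds only if some $\alpha^2/q$ has constant argument, that is, only if $q$ is a square.

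By \eqref{e.zero}, the pair $(\xi_-,\xi_+)$ almost surely determines a flow line $\mathcal L$ of unit area quadratic differentials that are not squares. Given a compact set $K'$ of such differentials, call $n\ge0$ \emph{good} if $\mathcal L$ meets $w_nK'$ and $w_k\ne w_n$ for all $k>n$. The walk is transient, so for $K'$ large, $0$ is good with positive probability. By the ergodic theorem, the good indices almost surely have positive density.

For good $n$, pick $q_n\in\mathcal L\cap w_nK'$. The corresponding $w_n$ are distinct. By proper discontinuity, a unit segment of $\mathcal L$ contains $q_n$ for boundedly many good $n$. Also, $\beta\le1-c$ on the unit neighborhood of $q_n$ in $\mathcal L$.

Let $j$ be the first good index, and let $N$ be large. At least $cN$ of the good indices $n\le N$ have $q_n$ on the same side of $q_j$. Let $q_k$ be the farthest of these points. Then $\beta\le1-c$ on a subset of $[q_j,q_k]$ of length at least $cN$, for a smaller $c$. Integrating, we see that the action $\rho$ on $H^1(S,\R)$ satisfies
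\[
\log\|\rho(w_k)\|\le\dT(X,w_kX)-cN+O(1),
\]
where $c>0$ and the error term do not depend on $N$. We have $k\le N$, and $k\to\infty$ as $N\to\infty$. Dividing by $k$ shows that the top exponent is at most $\ell(\mu)-c$.
\end{proof}

\section{Application to the central limit theorem}\label{s.clt}

H.~Al-Saqban and G.~Forni \cite{ASF} proved a central limit theorem for the exterior powers of the Kontsevich--Zorich cocycle. Along the Teichm\"uller flow, they showed that the variance is positive for the first exterior power when the spectrum is simple. F.~Arana-Herrera and G.~Forni \cite{AF} ask when it is positive for the higher powers. Theorem~\ref{t.walk} gives an answer.

Let $E_0\subset H^1(S,\R)$ be the image of $V$. It contains the tautological plane. It is symplectic, and the Zariski closure of $\Gamma$ acting on it is $\Sp(E_0)$; see \cite{Fi2,EFW}.

\begin{theorem}\label{t.clt}
Let $E\subset H^1(S,\R)$ be a $\Gamma$-invariant subspace, and let $1\le k\le\frac12\dim E$ satisfy $\lambda_k(E)>\lambda_{k+1}(E)$. Put
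\[
F(t,\omega)=\log\big\|\Lambda^k\big(G_t^{KZ}(\omega)|_E\big)\big\|-\big(\lambda_1(E)+\dots+\lambda_k(E)\big)t .
\]
Under $m$, the variable $F(t,\cdot)/\sqrt t$ converges in law to a centered Gaussian as $t\to\infty$. The variance is positive, except when $k=1$ and $E\supset E_0$, in which case $F\equiv0$.
\end{theorem}

The symplectic complement of the tautological plane in $E_0$ is not flat in general. It is covered by applying the theorem to $E_0$ with $k+1$ in place of $k$.

\begin{proof}
Let $\rho$ be the action on all of $H^1(S,\R)$. We use the walk and the notation of the proof of Theorem~\ref{t.simple}; now $H^\circ$ is semisimple. Let $\pm\chi_1,\dots,\pm\chi_d$ be the weights on $E_0$, with $1=\chi_1(\lambda)>\dots>\chi_d(\lambda)>0$. Let $\varpi$ be the sum of the $k$ weights of $E$ that are largest at $\lambda$, and put
\[
L=\varpi-\varpi(\lambda)\chi_1\in\fa^*,\qquad\kappa_n=\kappa(\rho(w_n)^{-1}).
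\]
Note that $L(\lambda)=0$.

We have $\|G_t^{KZ}\|=e^t$, and there are gaps $\lambda_1>\lambda_2$ and $\lambda_k(E)>\lambda_{k+1}(E)$. So \eqref{e.compare} and \eqref{e.lln} give, almost surely for large $n$,
\[
T_n=\chi_1(\kappa_n)+O(1),\qquad F(T_n,\omega)=L(\kappa_n)+O(1).
\]
For a Zariski dense walk with an exponential moment on a connected real semisimple group, the centered Cartan projection satisfies the invariance principle. The limiting Gaussian vector $\mathcal N$ is \emph{nondegenerate} on $\fa$. See \cite{GG} and \cite[Chapter 13]{BQ} for the limit law, and \cite{CDM} for the invariance principle.

Let $n(t)$ be the last $n$ with $T_n\le t$. Then $n(t)/t\to1/\ell$ almost surely. By the exponential moment, $t-T_{n(t)}=O(\log t)$ almost surely. Also, $F$ is Lipschitz in $t$. Hence $F(t,\omega)/\sqrt t$ converges in law to $\ell^{-1/2}L(\mathcal N)$, when $\omega$ is the random point of Theorem~\ref{t.walk}(iii).

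The law of this point is absolutely continuous, $g_1$ is ergodic, and $F(t,g_1\omega)-F(t,\omega)$ is bounded. By Eagleson's theorem in the form of \cite[Theorem 1]{Zw}, the same convergence holds under $m$.

It remains to show that $L\ne0$ outside the exceptional case. The Lie algebra of $H$ is a sum of ideals $\mathfrak{sp}(E_0)\oplus\mathfrak h'$, where $\mathfrak h'$ acts trivially on $E_0$. We claim that $\mathfrak{sp}(E_0)$ acts trivially on the symplectic complement $E_0^\perp$. The highest weight of a nontrivial irreducible module of $\mathfrak{sp}(E_0)$ is $\sum n_i\chi_i$, with $n_1\ge1$ and all $n_i\ge0$. So it is at least $1$ at $\lambda$. Every module of $\mathfrak h'$ has a weight that is nonnegative at $\lambda$. A nontrivial action would thus produce an exponent at least $1$ on $E_0^\perp$, contradicting $\lambda_2<1$.

Consequently, either $E\subset E_0^\perp$, or $E=E_0\oplus E'$ with $E'\subset E_0^\perp$. Let $h\in\fa\cap\mathfrak{sp}(E_0)$ be the vector with $\chi_1(h)=1$ and $\chi_i(h)=0$ for $i>1$. In the first case,
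\[
L(h)=-\big(\lambda_1(E)+\dots+\lambda_k(E)\big).
\]
In the second case, for $k\ge2$,
\[
L(h)=-\big(\lambda_2(E)+\dots+\lambda_k(E)\big).
\]
The exponents of $E$ add up to zero, and in the second case they still do after removing $\pm1$. Since $\lambda_k(E)>\lambda_{k+1}(E)$, it follows that $L(h)<0$ in both cases.
\end{proof}

\end{document}
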